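\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\top}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sF}{\mathsf F}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lto}{\rightsquigarrow}
\DeclareMathOperator*{\plim}{p-lim}
\DeclareMathOperator{\mmse}{mmse}
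\DeclareMathOperator{\MSE}{MSE}
\DeclareMathOperator{\snr}{snr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title{Orthogonal Approximate Message Passing for Extensive-Rank Matrix Factorization: State Evolution and Optimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an orthogonal approximate message passing (OAMP) algorithm for the rectangular spiked model whose rank is proportional to its dimensions. The factors have i.i.d.\ entries and come with entrywise side information. The noise is rotationally invariant with an arbitrary bounded spectrum. We prove an exact state evolution, which for the optimal denoisers is a recursion on two scalars. We then prove that this recursion gives the smallest mean-squared error attainable with a bounded number of matrix products, spectral maps and entrywise maps. For Gaussian noise and finitely valued side information, no polynomial estimator of constant degree does better either. For strongly log-concave priors in Gaussian noise at low signal strength, the algorithm is Bayes-optimal. Unlike at rank one, weak side information is never amplified: revealing a fraction $\epsilon$ of the entries lets these algorithms explain only $O(\epsilon)$ of the variance of the factors, even without noise.
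\end{abstract}

\section{Introduction}
We study the recovery of two factors $U_*\in\R^{M\times K}$ and $V_*\in\R^{N\times K}$ from entrywise side information and from
\begin{equation}\label{eq:model}
Y=\theta\,U_*V_*^\T+W\in\R^{M\times N}.
\end{equation}
Here $W$ is rotationally invariant (RI) noise, $\theta>0$ is the signal strength, and the rank $K$ is \emph{proportional} to $M$ and $N$. This is the basic model of dictionary learning and of blind calibration, where the side information is an imperfect copy of one factor \cite{KMZ,KKMSZ}.

At rank one with Gaussian noise, approximate message passing (AMP) has an exact state evolution \cite{MV}. It is optimal among first-order methods \cite{MWu} and among low-degree polynomials \cite{MWein,FJSW}. For RI noise, Dudeja, Liu and Ma \cite{DLM} combined the OAMP principle \cite{MP,RSF} with spectral denoising and proved optimality among iterative methods in the symmetric model. Chen, Liu and Ma \cite{CLM} gave the rectangular algorithm and conjectured that it is optimal. Its fixed points match the replica prediction of \cite{CSB}.

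At extensive rank the corresponding theory has been missing. The BiG-AMP algorithm and a heuristic state evolution were derived in \cite{KMZ,PSC,KKMSZ}, but that derivation was later found to neglect terms of leading order \cite{MKMZ}. A bilinear version of vector AMP was proposed in \cite{AHBM}. Most recent work concerns the easier task of denoising the product $U_*V_*^\T$ \cite{BABP,PM,HCMZY}. For that task spectral shrinkage is conjectured to be optimal among low-degree polynomials \cite{Sem}, while the factors are believed to be hard to find \cite{BCKO}. To our knowledge, no message passing algorithm for the factors has had a proved state evolution in this regime, and the best error attainable by iterative methods has not been identified even conjecturally.

In this work we give such an algorithm and prove that it is optimal. It alternates a scalar denoiser, which uses the prior, with a noncommutative polynomial in $Y$ and the current estimates, which treats the factors as Gaussian. Theorem~\ref{thm:se} is its state evolution, and Theorem~\ref{thm:ach} gives the error of its optimal version. Theorems~\ref{thm:iter} and~\ref{thm:ld} are matching lower bounds for iterative algorithms and for constant-degree polynomials. Together with Proposition~\ref{prop:bayes}, they establish the extensive-rank counterpart of the conjecture in \cite{CLM}. The lower bounds concern a fixed number of steps or a fixed degree, and Bayes optimality is proved only in the regime of Proposition~\ref{prop:bayes}.

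The proofs, given in the appendices, rest on a duality. The nonlinear part of a matrix product has Gaussian entries, and the nonlinear part of an entrywise map multiplies like a Gaussian matrix. We prove both facts together using graph matrices \cite{AMP} indexed by series--parallel graphs. Such expansions were applied to vector iterations in \cite{JP}, and the second fact is known for a single orthogonally invariant matrix \cite{SW}. The Fock space is standard in free probability \cite{MS}. The plan of the lower bounds follows \cite{MWu,DLM,MWein}.

\subsection{Notation and Assumptions}
Let $I_1,I_2,I_3$ be disjoint index sets of sizes $M,N,K$. An index in $I_a$ has \emph{color} $a$. A matrix indexed by $I_a\times I_b$ has \emph{shape} $(a,b)$, and the shape is \emph{mixed} if $a\ne b$. We write $u=(1,3)$, $v=(2,3)$, $y=(1,2)$. Matrices are scaled to have operator norm of order one, and we set
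\[
X[i,j]\triangleq\sqrt K\,X_{ij},\qquad \ip X{X'}\triangleq\frac1{|I_a||I_b|}\sum_{i,j}X[i,j]X'[i,j],\qquad \|X\|^2\triangleq\ip XX .
\]
Limits in probability as $K\to\infty$ are denoted by $\plim$. A \emph{matrix polynomial} is a linear combination, with fixed coefficients, of products of its arguments and their transposes with compatible shapes.

A \emph{spectral map} $\eta(X)$ applies a bounded Lipschitz function $\eta$ with $\eta(0)=0$ to the singular values of $X$. The choice $\eta(s)=\min(s,L)$ is written $[X]_L$. An \emph{entrywise map} $\phi\{X_1,\dots,X_k;A\}$ is the matrix whose rescaled entries are $\phi(X_1[i,j],\dots,X_k[i,j];A_{ij})$ minus their average. Here $\phi(x;a)$ is Lipschitz in $x$ uniformly in $a$, and $\phi(0;A_{ij})$ is square integrable.

\begin{assumption}[Signal and Noise Models]\label{ass}
\leavevmode
\begin{enumerate}
\item[(a)] $M\le N$, $M/K\to\delta_1\in(0,\infty)$ and $N/K\to\delta_2\in(0,\infty)$. We put $\delta_3=1$.
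\item[(b)] The pairs $(U_*[i,k],A_{ik})$ and $(V_*[j,k],B_{jk})$ are independent copies of $(\sU_*,\sA)$ and $(\sV_*,\sB)$. The variables $\sU_*,\sV_*$ have mean zero, variance one and all moments finite. The side information $\sA$ (resp.\ $\sB$) may be trivial, but it does not determine $\sU_*$ (resp.\ $\sV_*$).
\item[(c)] $W=O_1\mathrm{diag}(\sigma)O_2^\T$ with $O_1,O_2$ Haar orthogonal, where $O_1,O_2,\sigma$ and the variables in (b) are independent. We have $\|W\|_\op\le C$ with probability tending to one, and the spectral distribution of $WW^\T$ converges in probability to a law $\mu$. The case $W=0$ is allowed.
\end{enumerate}
\end{assumption}

\section{Preliminaries on the Gaussian Matrix Channel}
The state evolution involves two auxiliary channels. The first is scalar: for an independent $\sZ\sim\mathcal N(0,1)$,
\[
\mmse_u(\gamma)\triangleq\E\big(\sU_*-\E[\sU_*\mid\sqrt\gamma\,\sU_*+\sZ,\sA]\big)^2>0,
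\]
and $\mmse_v$ is defined likewise. The second takes the place of the spectral measures used at rank one.

\begin{definition}[Matrix Channel]\label{def:ch}
Fix $\rho=(\rho_u,\rho_v)\in[0,\infty)^2$. Let $U^\circ,V^\circ,N_u,N_v$ have i.i.d.\ $\mathcal N(0,1/K)$ entries, independent of each other and of $W$. Put
\[
Y^\circ=\theta U^\circ V^{\circ\T}+W,\qquad R_u=\sqrt{\rho_u}\,U^\circ+N_u,\qquad R_v=\sqrt{\rho_v}\,V^\circ+N_v .
\]
With the infimum over matrix polynomials $P$, define
\[
m_u(\rho)\triangleq\inf_P\ \plim\|U^\circ-P(Y^\circ,R_u,R_v)\|^2 .
\]
Define $m_v(\rho)$ and $m_s(\rho)$ in the same way for the targets $V^\circ$ and $U^\circ V^{\circ\T}$.
\end{definition}

The limits exist by Appendix~\ref{app:calc} and do not involve the priors. For a given degree, the best $P$ solves a finite linear system whose entries are limiting traces of products of Gaussian matrices and $W$. We do not have a closed form for $m_u$, but the following bounds are explicit.

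\begin{lemma}\label{lem:ch}
The following hold, as do the symmetric statements for $m_v$.
\begin{enumerate}
\item[(a)] $1/m_u(\rho)-1\le C_0(\rho_u+\rho_v)$, where $C_0$ depends only on $\delta_1,\delta_2$.
\item[(b)] Let $\mathsf x,\mathsf y$ be independent, with the limiting spectral laws of $N_uN_u^\T$ and $N_vN_v^\T$. Let $\Delta=\int\lambda\,d\mu/(\delta_2\theta^2)$. Then
\[
m_u(\rho)\le\frac{1-\kappa_u}{1+\rho_u},\qquad \kappa_u\triangleq\delta_2\,\E\frac{\rho_v\mathsf y}{1+\rho_u\mathsf x+\rho_v\mathsf y+\Delta(1+\rho_u)(1+\rho_v)} .
\]
\end{enumerate}
\end{lemma}

\section{Orthogonal AMP Algorithm}
We give the formulas for the left factor. Those for the right factor are symmetric.

\subsection{OAMP Algorithm}
\begin{definition}[OAMP Algorithms]\label{def:oamp}
Given \emph{iterate denoisers} $f_t,g_t$ and matrix polynomials $P_t,Q_t$, called \emph{matrix denoisers}, set for $t\ge1$
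\begin{align*}
F_t&=f_t\{U_{\le t-1};A\},& U_t&=P_t(Y,[F_{\le t}]_L,[G_{\le t}]_L),\\
G_t&=g_t\{V_{\le t-1};B\},& V_t&=Q_t(Y,[F_{\le t}]_L,[G_{\le t}]_L),
\end{align*}
where $L$ is a sufficiently large constant. The denoisers must satisfy \eqref{eq:div} and \eqref{eq:tr} below.
\end{definition}

\subsection{State Evolution}
The state evolution variables are
\begin{equation}\label{eq:se}
\sU_t=\mu_{u,t}\sU_*+\sZ_{u,t},\qquad \sF_t=f_t(\sU_{\le t-1};\sA),
\end{equation}
where $(\sZ_{u,t})_t$ is a centered Gaussian sequence independent of $(\sU_*,\sA)$. Its parameters are defined recursively.

Let $(U^\circ,F^\circ_1,\dots,F^\circ_t)$ be matrices whose rescaled entries are i.i.d.\ centered Gaussian vectors with the covariance of $(\sU_*,\sF_1,\dots,\sF_t)$. Define $(V^\circ,G^\circ_{\le t})$ likewise, independently. Put $P^\circ_t=P_t(Y^\circ,F^\circ_{\le t},G^\circ_{\le t})$ and
\begin{equation}\label{eq:par}
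\mu_{u,t}=\plim\ip{P^\circ_t}{U^\circ},\qquad \E\sZ_{u,s}\sZ_{u,t}=\plim\ip{P_s^\circ-\mu_{u,s}U^\circ}{P_t^\circ-\mu_{u,t}U^\circ}.
\end{equation}
The iterate denoisers are centered and \emph{divergence-free}, and the matrix denoisers are \emph{trace-free}:
\begin{align}
\E\sF_t=0,\qquad \E[\sZ_{u,s}\sF_t]&=0\qquad(s<t),\label{eq:div}\\
\plim\ip{P^\circ_t-\mu_{u,t}U^\circ}{F^\circ_s}&=0\qquad(s\le t).\label{eq:tr}
\end{align}
Both conditions can be enforced by subtracting from a denoiser a constant and a linear combination of its inputs $U_s$, respectively a linear combination of its inputs $F_s$.

\begin{theorem}[State Evolution]\label{thm:se}
Under Assumption~\ref{ass}, for each fixed $t$ and each $h$ admissible in an entrywise map,
\[
\plim\frac1{MK}\sum_{i,k}h(U_*[i,k],U_1[i,k],\dots,U_t[i,k];A_{ik})=\E\,h(\sU_*,\sU_1,\dots,\sU_t;\sA),
\]
and the empirical second moments also converge. Moreover, inner products between matrix polynomials in $(U_*,V_*,W,[F_{\le t}]_L,[G_{\le t}]_L)$ have the same limits as for $(U^\circ,V^\circ,W,F^\circ_{\le t},G^\circ_{\le t})$.
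\end{theorem}

\subsection{Optimal OAMP Algorithm}
Starting from $\gamma_{u,0}=\gamma_{v,0}=0$, and with $\rho_t=(\rho_{u,t},\rho_{v,t})$, define
\begin{equation}\label{eq:rec}
\rho_{u,t}=\frac1{\mmse_u(\gamma_{u,t-1})}-1-\gamma_{u,t-1},\qquad
\gamma_{u,t}=\frac1{m_u(\rho_t)}-1-\rho_{u,t}.
\end{equation}
Let $\phi_t$ be the posterior mean in the scalar channel at $\gamma_{u,t}$. Let $P^*_t$ be a near-minimizer in Definition~\ref{def:ch} at $\rho_t$. The optimal algorithm is
\begin{equation}\label{eq:opt}
\sqrt{\rho_{u,t}}\,F_t=\frac{\phi_{t-1}\{U_{t-1};A\}}{\mmse_u(\gamma_{u,t-1})}-\sqrt{\gamma_{u,t-1}}\,U_{t-1},\qquad
\sqrt{\gamma_{u,t}}\,U_t=\frac{P_t^*(Y,[F_t]_L,[G_t]_L)}{m_u(\rho_t)}-\sqrt{\rho_{u,t}}\,F_t .
\end{equation}
A matrix whose parameter is zero is left out. To implement \eqref{eq:opt}, replace $\phi_{t-1}$ by a Lipschitz approximation, clip the last $F_t$, and adjust the subtracted terms so that \eqref{eq:div} and \eqref{eq:tr} hold exactly. An iteration costs $O(K^3)$ operations.

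\begin{theorem}[Error of Optimal OAMP]\label{thm:ach}
The sequences in \eqref{eq:rec} are finite and nondecreasing. For every $t$ and $\varepsilon>0$, some implementation of \eqref{eq:opt} with $t$ iterations yields estimates of $U_*$, $V_*$ and $U_*V_*^\T$ with limiting squared errors at most
\[
\mmse_u(\gamma_{u,t})+\varepsilon,\qquad \mmse_v(\gamma_{v,t})+\varepsilon,\qquad m_s(\rho_t)+\varepsilon .
\]
\end{theorem}

The three quantities $\mmse_u(\gamma_{u,t})$, $\mmse_v(\gamma_{v,t})$ and $m_s(\rho_t)$ are nonincreasing in $t$. We denote their limits by $\MSE_u^*$, $\MSE_v^*$ and $\MSE_s^*$.

\subsection{Optimality among Iterative Algorithms}
\begin{definition}[Iterative Algorithms]\label{def:alg}
An iterative algorithm is a finite list of matrices, specified independently of $K$. It starts with $Y$ and the identity matrices. Each later matrix is one of the following:
\begin{enumerate}
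\item[(a)] a linear combination or a transpose of earlier matrices;
\item[(b)] a product $\eta(X)\eta'(X')$ of spectral maps of earlier matrices;
\item[(c)] an entrywise map of earlier matrices of a common shape $u$, $v$ or $y$, which may use the side information and independent Gaussian variables attached to each position.
\end{enumerate}
\end{definition}

This class contains OAMP, spectral shrinkage, and the projected or clipped forms of gradient descent, proximal methods, Langevin schemes and ridge-regularized alternating least squares.

\begin{theorem}[Optimality]\label{thm:iter}
Under Assumption~\ref{ass}, for any output $\hat U$ of an iterative algorithm, $\plim\|U_*-\hat U\|^2$ exists and is at least $\MSE^*_u$. The same holds for $V_*$ with $\MSE_v^*$, and for $U_*V_*^\T$ with $\MSE_s^*$.
\end{theorem}

\section{Results for Specific Models}
\subsection{I.I.D. Gaussian Noise}
In this subsection $W$ has i.i.d.\ $\mathcal N(0,1/K)$ entries. Suppose first that $\sA,\sB$ take finitely many values. An estimator has \emph{degree $D$} if its entries are polynomials of degree at most $D$ in the entries of $Y$ and the indicators $\mathbf 1\{A_{ik}=a\}$, $\mathbf 1\{B_{jk}=b\}$. Its coefficients are arbitrary and may depend on $K$.

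\begin{theorem}[Low-Degree Optimality]\label{thm:ld}
For fixed $D$, every sequence of degree-$D$ estimators satisfies $\liminf\E\|U_*-\hat U\|^2\ge\MSE_u^*$. If the priors are sub-Gaussian, this bound is approached as $D\to\infty$. The same holds for $V_*$ and $U_*V_*^\T$.
\end{theorem}

Without side information $\rho_t=0$, and $\MSE^*_s$ is the error of spectral shrinkage, as anticipated in \cite{Sem}. The next result does not require finitely valued side information.

\begin{proposition}[Bayes Optimality]\label{prop:bayes}
Suppose that the conditional densities of $\sU_*$ given $\sA$ and of $\sV_*$ given $\sB$ have the form $e^{-\psi(x;a)}$, with $\psi$ twice continuously differentiable in $x$ and $0<c\le\partial_x^2\psi\le C$. There is $\theta_0>0$ such that for $\theta\le\theta_0$,
\[
\E\big\|U_*-\E[U_*\mid Y,A,B]\big\|^2\longrightarrow\MSE_u^*,
\]
and likewise for $V_*$.
\end{proposition}

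\subsection{General Noise with Partially Revealed Factors}
At rank one, a signal above the spectral threshold is detected with no side information at all. At extensive rank, no signal strength compensates for weak side information.

\begin{proposition}\label{prop:rev}
Suppose that the side information reveals each entry of $U_*$ and $V_*$ independently with probability $\epsilon<1$.
\begin{enumerate}
\item[(a)] $\MSE_u^*,\MSE_v^*\ge1-C\epsilon$, where $C$ depends only on the priors and on $\delta_1,\delta_2$, and not on $\theta$ or $\mu$.
\item[(b)] If $W=0$ and the priors have finite support, then $\MSE_u^*=\MSE_v^*=0$ for all $\epsilon$ close enough to one. This holds for all $\delta_1,\delta_2$, including the case where $K$ exceeds $M$ and $N$.
\end{enumerate}
\end{proposition}

\appendix
\section{A Calculus for Products and Entrywise Maps}\label{app:calc}
\subsection{Diagrams}
To each pair of indices of different colors we attach an independent variable. For $i\in I_1$, $j\in I_2$, $k\in I_3$,
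\[
\omega_{ik}=(U_*[i,k],A_{ik},\Xi_{ik}),\qquad\omega_{jk}=(V_*[j,k],B_{jk},\Xi_{jk}),\qquad\omega_{ij}=(\Gamma[i,j],\Xi_{ij}).
\]
Here $\Gamma[i,j]$ is standard Gaussian, and each $\Xi_e$ is a sequence of independent standard Gaussians. The $\Xi_e$ supply the randomness of algorithms and all auxiliary Gaussian matrices. The matrix $\Gamma$ is coupled to $W$ in Lemma~\ref{lem:tr}(d).

A \emph{label} is a centered function of one $\omega_e$ with all moments finite. A \emph{diagram} $\alpha$ is a finite simple graph, properly colored by $\{1,2,3\}$, with a label $h_e$ on each edge. It has two distinct ordered roots and no isolated non-root vertex. If it has $n_\alpha$ non-root vertices, put
\[
z_\alpha(i,j)=K^{-n_\alpha/2}\sum_\varphi\prod_eh_e(\omega_{\varphi(e)}),
\]
summed over injective color-preserving maps $\varphi$ sending the roots to $i,j$. Let $Z_\alpha$ be the matrix with $Z_\alpha[i,j]=z_\alpha(i,j)$ for $i\ne j$ and zero diagonal. Since labels are centered,
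\begin{equation}\label{eq:ip}
\E\,z_\alpha(i,j)z_\beta(i,j)\to\ip\alpha\beta\triangleq\prod_{w}\delta_{\mathrm{color}(w)}\sum_{\chi}\prod_e\E[h_eh'_{\chi(e)}].
\end{equation}
Here $w$ runs over the non-root vertices of $\alpha$, the $h'$ are the labels of $\beta$, and $\chi$ runs over isomorphisms of rooted colored graphs. If the labels come from an orthonormal family, non-isomorphic labelled diagrams are exactly orthogonal.

All moments of $z_\alpha$ are bounded. Indeed, a term of $\E z_\alpha^{2p}$ vanishes unless every edge, and hence every non-root index, is used by two of the $2p$ copies. This leaves $O(K^{pn_\alpha})$ terms. The same count shows that if $\alpha$ is connected, the average of $z_\alpha(i,j)$ over $(i,j)$ has second moment $O(K^{-2})$.

A \emph{polynomial array} is a matrix whose entries are polynomials of bounded degree in finitely many fixed labels, and which is equivariant under permutations of each $I_a$. Its coefficients may depend on $K$. Its off-diagonal entries are combinations of a fixed finite list of orthogonal $z_\alpha$, and its diagonal entries are combinations of their one-rooted analogues. Every $L^p$ norm of an entry is therefore at most a constant times its $L^2$ norm.

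A polynomial array $E$ is \emph{negligible} if $\E\|E\|_F^2=O(K^\varepsilon)$ for all $\varepsilon>0$. In that case all moments of $\|E\|_F$ are $O(K^\varepsilon)$. For mixed shapes, so are all moments of $\max_{i,j}|E[i,j]|$.

\emph{Series--parallel} (SP) diagrams are generated from single edges by two operations. Series composition glues the second root of one diagram to the first root of another. Parallel composition glues both roots. It is allowed only for mixed shapes, and only when at most one of the two diagrams has an edge joining its roots (a \emph{root edge}).

A \emph{block} is an edge or a parallel composition. A \emph{chain} is a series of at least two blocks. We use the following elementary facts.
\begin{itemize}
\item Every SP diagram is uniquely a series of blocks.
\item Every SP diagram of mixed shape is uniquely a parallel composition of chains and at most one root edge. The interiors of these chains are the components left after deleting both roots.
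\item Deleting one root leaves an SP diagram connected, and no vertex separates the roots of a block.
\end{itemize}

\begin{lemma}\label{lem:norm}
For an SP diagram $\alpha$, all moments of $\|Z_\alpha\|_\op$ and of $\max_{i,j}|z_\alpha(i,j)|$ are $O(K^\varepsilon)$ for every $\varepsilon>0$.
\end{lemma}
\begin{proof}
The second claim follows from the moment bound. For the first it suffices to show $\E\Tr(Z_\alpha Z_\alpha^\T)^p=O(K)$ for every $p$. We use the separator count of \cite{AMP,JPRTX}.

A term of the trace consists of $2p$ consecutive copies of $\alpha$ or its transpose, and it has weight $O(K^{-p(n_\alpha+1)})$. In a given copy, call an index \emph{old} if it occurs in an earlier copy and \emph{recurring} if it occurs in a later one. The starting index of the trace counts as both.

In a nonzero term each edge occurs in another copy, so its endpoints are both old or both recurring. The first root of a copy is old and the second is recurring. Hence some vertex on a path between them is both. So in each copy the numbers of non-old and of non-recurring vertices add up to at most $n_\alpha+1$. Every index other than the starting one is non-old exactly once and non-recurring exactly once. There are thus at most $1+p(n_\alpha+1)$ distinct indices.
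\end{proof}

\subsection{The Limit Space}
Let $H^0_{ab}$ be the span of the SP diagrams of shape $(a,b)$, multilinear in the labels, with inner product \eqref{eq:ip}. When $a=b$, adjoin a vector $1_a$ orthogonal to the diagrams, with $\|1_a\|^2=1/\delta_a$. Extend $\alpha\mapsto Z_\alpha$ to a linear map $Z(\cdot)$ with $Z(1_a)$ the identity matrix. Let $H_{ab}$ be the completion, and write $H^0$, $H$ for the sums over shapes. Let $\cP$ and $\cS$ be the closed spans of the blocks and of the chains. For a mixed shape $s$ we have $H_s=\cP_s\oplus\cS_s$. The space has two descriptions.

\emph{As a Fock space.} The inner product of two series of blocks factorizes over the blocks, with a factor $\delta_b$ for each junction of color $b$. So $H$ is the full Fock space over $\cP$, with series composition as the tensor product $\otimes$ and with vacua $1_a$. For $\pi\in\cP_{ab}$ define
\begin{equation}\label{eq:fock}
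\pi\cdot(\beta_1\otimes\dots\otimes\beta_l)=\pi\otimes\beta_1\otimes\dots\otimes\beta_l+\delta_b\ip{\pi^\T}{\beta_1}\,\beta_2\otimes\dots\otimes\beta_l,\qquad\pi\cdot1_b=\pi .
\end{equation}
An empty tensor product is $1_a$, and the inner product is zero unless the shapes match. The two terms are the \emph{creation} and \emph{annihilation} operators $\mathsf c(\pi)$ and $\mathsf a(\pi)$. Both have norm at most $C\|\pi\|$.

\emph{As a space of random variables.} Fix a mixed shape $s$. Let $\omega$ have the law of the $\omega_e$ of that shape. Let $(\sZ(\sigma))_{\sigma\in\cS_s}$ be an independent centered Gaussian process with covariance $\ip\sigma{\sigma'}$. Send the diagram with root edge $h$ and chains $\sigma_1,\dots,\sigma_k$ to $h(\omega)$ times the Wick product of $\sZ(\sigma_1),\dots,\sZ(\sigma_k)$, omitting $h$ if there is no root edge. By \eqref{eq:ip} this is an isometry, and its range is dense among centered variables. Thus
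\begin{equation}\label{eq:class}
H_s=\{\text{centered square-integrable functions of }(\omega,\sZ)\},
\end{equation}
and $\cS_s$ is the space of the Gaussian variables $\sZ(\sigma)$. In particular $\sU_*\in\cP_u$, $\sV_*\in\cP_v$ and $\Gamma\in\cP_y$ are single edges.

A polynomial array is \emph{tame with limit $\xi$} if it equals $Z(\xi_K)$ plus a negligible array, where $\xi_K\to\xi$ in a fixed finite-dimensional subspace of $H^0$.

\begin{lemma}[Product Rules]\label{lem:prod}
Let $X,X'$ be tame with limits $\xi,\xi'$.
\begin{enumerate}
\item[(a)] If the shapes are compatible, $XX'$ is tame. Its limit $\xi\cdot\xi'$ defines an associative product on $H^0$, which is generated by the blocks and the $1_a$ and satisfies \eqref{eq:fock}.
\item[(b)] If both have the same mixed shape, the array with rescaled entries $X[i,j]X'[i,j]$ is a constant tending to $\E\xi\xi'$ plus a tame array. The limit of the latter is $\xi\xi'-\E\xi\xi'$, with the product taken in \eqref{eq:class}.
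\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:norm}, either product of a negligible array with a tame one is negligible. It suffices to multiply a diagram by a generator, meaning a block in (a), and a root edge or a chain in (b). Indeed, the resulting formulas express every SP diagram, by induction, as a polynomial in generators up to a negligible array.

Glue the two diagrams and split the sum according to which further vertices of the first coincide with vertices of the second. On each doubled edge write $hh'=\E hh'+(hh'-\E hh')$, and delete the edge when the first summand is chosen. Suppose that a term has $m$ identifications and that $\iota$ non-root vertices become isolated. Summing over the isolated vertices shows that the term is
\begin{equation}\label{eq:size}
O(K^{(\iota-m)/2})\cdot z_\gamma
\end{equation}
for some diagram $\gamma$. Terms with $\iota<m$ are negligible. All edges at an isolated vertex are doubled, so each of its neighbors is shared by the two diagrams.

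(b) Multiplication by a root edge is exact. Now multiply $\alpha$ by a chain $\sigma$. Only identified vertices can become isolated, so $\iota\le m$. Equality requires that all identified vertices be isolated. They then form a union of components of the interior of $\sigma$, and also of the interior of $\alpha$. Either there are none, which gives the parallel composition, or $\sigma$ is matched with one chain $\sigma'$ of $\alpha$. The second case removes $\sigma'$, with a coefficient tending to $\ip\sigma{\sigma'}$. This is the rule for multiplying a Wick product by $\sZ(\sigma)$.

(a) Let $\pi$ be a block with roots $i,k$, and let $\beta$ have roots $k,j$, with $k$ summed. Take first $i\ne j$. Call an identified vertex a \emph{boundary} vertex if it is $i$, $j$, or not isolated. Then
\[
\iota-m=\mathbf 1\{k\text{ isolated}\}-\#\{\text{boundary vertices}\}.
\]
Suppose that $k$ is not isolated and there is no boundary vertex. The identified vertices are closed under adjacency in the connected graph $\pi-k$ and do not include $i$. So there are none, and we obtain $\pi\otimes\beta$.

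Suppose that $k$ is isolated. Every path from $k$ to $i$ in $\pi$ meets a boundary vertex, so there is at least one. If there is exactly one, it is $i$, because $\pi$ is a block. Then all of $\pi-i$ is isolated. The vertex of $\beta$ identified with $i$ separates $k$ from $j$, and the part of $\beta$ before it is matched with $\pi^\T$. That part is the first block of $\beta$, and we obtain the annihilation term.

For $i=j$ the same count gives $O(K^{(\iota-m-1)/2})$ for the unscaled entry. This is negligible unless $\iota=m+1$. In that case $k$ and all identified vertices are isolated, so $\beta$ is matched entirely with $\pi^\T$. This gives $\delta_b\ip{\pi^\T}\beta1_a$. Associativity is inherited from matrix multiplication.
\end{proof}

Taking traces in (a) gives $\plim\ip{Z(\xi)}{Z(\xi')}=\ip\xi{\xi'}$. By \eqref{eq:fock}, multiplication by $\xi\in H^0$ and by $\xi^\T$ has norm at most some $C_\xi$. Hence
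\[
\lim K^{-1}\E\Tr(Z(\xi)Z(\xi)^\T)^p\le C\,C_\xi^{2p}\qquad\text{for all }p.
\]
Letting $p\to\infty$, we obtain for every $L>C_\xi$ that
\begin{equation}\label{eq:clip}
Z(\xi)-[Z(\xi)]_L\to0\quad\text{in every normalized Schatten norm of finite order, in probability.}
\end{equation}
If $\xi$ is a combination of blocks, we may take $C_\xi=C\|\xi\|$.

\subsection{Limits of General Matrices}
Write $X\lto\xi\in H$ if for every $\varepsilon>0$ there is $\zeta\in H^0$ with
\[
\|\xi-\zeta\|<\varepsilon,\qquad\limsup\mathbb P(\|X-Z(\zeta)\|>\varepsilon)<\varepsilon .
\]
This convergence is linear and implies convergence of inner products. If $X$ can be approximated in this sense by matrices that have limits, then those limits converge, and $X$ converges to their limit. Call a matrix \emph{bounded} if its operator norm is at most a constant with probability tending to one. Call $\xi$ \emph{bounded} if it is the limit of a bounded matrix. By \eqref{eq:clip}, elements of $H^0$ are bounded. Matrices such as $U_*$, $V_*$ and $\Gamma$ are bounded \cite{BS}.

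\begin{lemma}\label{lem:tr}
\leavevmode
\begin{enumerate}
\item[(a)] Let $X_l\lto\xi_l\in H_s$ for $l\le k$, with $s$ mixed. Let $\phi(x;\omega)$ be uniformly Lipschitz in $x$, with $\phi(0;\omega)\in L^2$. Then the average of $\phi(X_1[i,j],\dots,X_k[i,j];\omega_{ij})$ converges in probability to $\E\phi(\xi;\omega)$. The centered matrix converges to $\phi(\xi;\omega)-\E\phi(\xi;\omega)$.
\item[(b)] The product extends to bounded elements, and products of bounded matrices converge to the products of their limits. Let $\mathfrak B$ be an algebra of bounded elements, closed under transposition. If $X,X'$ have limits in $\overline{\mathfrak B}$, so does $\eta(X)\eta'(X')$ for any spectral maps $\eta,\eta'$.
\item[(c)] If $X\lto\xi\in\cP$, then $[X]_L\lto\xi$ for $L>C\|\xi\|$, and multiplication by $\xi$ is given by \eqref{eq:fock}.
\item[(d)] One can couple $\Gamma$ and $W$ so that $W\lto\mathsf W$, a bounded element in the closure of the algebra generated by $\Gamma$ and $\Gamma^\T$.
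\end{enumerate}
\end{lemma}
\begin{proof}
(a) By the Lipschitz property we may take $X_l=Z(\xi_l)$ with $\xi_l\in H^0$. By Lemma~\ref{lem:prod}(b), the entries of interest are then $\Phi(\omega_{ij},z)$ up to $o(1)$ in $L^2$. Here $z=(z_\sigma(i,j))_\sigma$ for finitely many chains $\sigma$, and $\Phi(\omega,\sZ)=\phi(\xi;\omega)$. The vector $z$ does not involve $\omega_{ij}$, and by the same lemma its moments converge to those of $(\sZ(\sigma))_\sigma$.

Choose a polynomial $Q$ in $z$, with bounded functions of $\omega$ as coefficients, such that $\E|\Phi-Q|^2(\omega,\sZ)<\varepsilon$. The function $z\mapsto\E_\omega|\Phi-Q|^2$ is continuous with polynomial growth. So the same bound holds at $(\omega_{ij},z)$ for large $K$. The array $Q$ is a convergent constant plus a tame array, and the entries of a tame array average to $o(1)$. Let $\varepsilon\to0$.

(b) For bounded $X,X',B,B'$ we have
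\[
\|XX'-BB'\|\le C\|X-B\|\,\|X'\|_\op+C\|B\|_\op\|X'-B'\| .
\]
Choose $B=[Z(\zeta)]_L$ close to $X$, and then $B'=[Z(\zeta')]_{L'}$ close to $X'$. By \eqref{eq:clip} and H\"older's inequality, $BB'\lto\zeta\cdot\zeta'$. So $XX'$ has a limit, which depends only on the limits of $X$ and $X'$. Choosing $B,B'$ with limits in $\mathfrak B$ shows that products of bounded elements of $\overline{\mathfrak B}$ stay in $\overline{\mathfrak B}$.

The map $X\mapsto\eta(X)$ is Lipschitz in Frobenius norm, as one sees by applying the odd extension of $\eta$ to the symmetric dilation of $X$. So $\eta(X)$ is close to $\eta(B)$. The latter is close in operator norm to $Bp(B^\T B)$ for a polynomial $p$. Hence $\eta(X)$ has a bounded limit in $\overline{\mathfrak B}$.

(c) Approximate $\xi$ by a combination of blocks, and use \eqref{eq:clip} and the Lipschitz property of $[\cdot]_L$.

(d) Give $\Gamma$ the singular vectors of $W$ and the singular values $s_i$ of an independent Gaussian matrix, with both lists of singular values in increasing order. The limit law of the $s_i$ has compact support and no atoms. So the empirical law of $(s_i,\sigma_i)$ converges to that of $(s,T(s))$ for a bounded monotone $T$. Approximate $T$ in $L^2$ by odd polynomials.
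\end{proof}

In particular $Y\lto\mathsf Y\triangleq\theta\,\sU_*\cdot\sV_*^\T+\mathsf W$, and the limits in Definition~\ref{def:ch} and \eqref{eq:par} exist. From now on, subspaces of $\cP$ are graded by shape and closed under transposition. Algebras are closed under transposition and contain the $1_a$. For a closed subspace $E\subset\cP$, let $\cF(E)\subset H$ be the Fock space over $E$.

\begin{lemma}\label{lem:fock}
\leavevmode
\begin{enumerate}
\item[(a)] $\cF(E)$ is the closure of the algebra generated by $E$, and its projection on $\cP$ is $E$.
\item[(b)] Inner products between polynomials in $\mathsf W$ and finitely many elements of $\cP_u$ and $\cP_v$ are continuous functions of the Gram matrices of those elements.
\item[(c)] Let $\mathfrak B\subset\cF(E)$ be an algebra of bounded elements, and let $E'\subset\cP$ be orthogonal to $E$. The algebra generated by $\mathfrak B$ and $E'$ projects onto $\mathfrak B$ under the orthogonal projection on $\cF(E)$.
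\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:fock} by induction on the length of a tensor.

For (b), two families with the same Gram matrices are related by an isometry. Extend it by fixing $\Gamma$, and then to the Fock spaces. By \eqref{eq:fock} it intertwines multiplication by the generators and by polynomials in $\Gamma$. By continuity it also intertwines multiplication by $\mathsf W$. Nearby Gram matrices are realized by nearby families, and multiplication by $\pi\in\cP$ has norm at most $C\|\pi\|$. This gives continuity.

For (c), let $b\in\mathfrak B$ and $\pi,\pi'\in E'$. Since $E'\perp E$, formula \eqref{eq:fock} gives $b\cdot(\pi'\otimes\zeta)=b\otimes\pi'\otimes\zeta$, first for polynomials $b$ and then by continuity. Hence $\mathsf a(\pi)\,b\,\mathsf c(\pi')$ acts as a scalar, and the range of $b\,\mathsf c(\pi')$ is orthogonal to $\cF(E)$. Also, $\mathsf a(\pi)$ vanishes on $\cF(E)$.

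In a product $b_0\pi_1b_1\cdots\pi_kb_k$, write each $\pi_i$ as $\mathsf c(\pi_i)+\mathsf a(\pi_i)$. Replace factors $\mathsf a\,b\,\mathsf c$ by scalars for as long as possible. If no operator remains, the term lies in $\mathfrak B$. Otherwise the first remaining operator is a creation or the last is an annihilation, and the projection of the term is zero.
\end{proof}

\section{Proof of Lemma~\ref{lem:ch}}
We may clip $W$ without changing any limit. Operator norms then have bounded moments, so limits in probability are also limits of expectations.

\emph{(a)} Let $f=P(Y^\circ,R_u,R_v)$, $c=\plim\ip f{U^\circ}$ and $\tau^2=\plim\|f-cU^\circ\|^2$. It suffices to show $c^2\le C_0(\rho_u+\rho_v)\tau^2$. For this part, multiply $f,U^\circ,V^\circ,N_u,N_v$ by $\sqrt K$, drop the superscripts, and write $(\cdot,\cdot)$ for the Frobenius inner product.

For $k<l$ let $\Omega=e_ke_l^\T-e_le_k^\T$. With $W,R_u,R_v$ fixed, the flow $(U,V)\mapsto(Ue^{s\Omega},Ve^{s\Omega})$ preserves Lebesgue measure, the prior density, $Y^\circ$ and $f$. The derivative of the log-density along the flow is
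\[
S_\Omega=\sqrt{\rho_u}\,(N_u,U\Omega)+\sqrt{\rho_v}\,(N_v,V\Omega).
\]
Integration by parts gives $\E(f,U\Omega^2)+\E[(f,U\Omega)S_\Omega]=0$. We have $\sum_\Omega\Omega^2=-(K-1)I$ and $(U,U\Omega)=0$. Therefore
\[
(K-1)\,\E(f,U)=\sum_\Omega\E[(f-cU,U\Omega)S_\Omega].
\]
Moreover,
\[
\sum_\Omega(X,U\Omega)^2\le2\|U\|_\op^2\|X\|_F^2,\qquad\sum_\Omega\E S_\Omega^2=K(K-1)(\rho_uM+\rho_vN).
\]
Apply Cauchy--Schwarz and use $\|U\|_\op/\sqrt K\to1+\sqrt{\delta_1}$. In the limit,
\[
c^2\le2\delta_1^{-1}(1+\sqrt{\delta_1})^2(\delta_1\rho_u+\delta_2\rho_v)\,\tau^2 .
\]

\emph{(b)} Write $U^\circ=\bar U+\tilde U$ with $\bar U=\E[U^\circ\mid R_u]$. The residual $\tilde U$ is independent of $R_u$, and its rescaled entries have variance $e_u=1/(1+\rho_u)$. Do the same for $V^\circ$. Given $R_u,R_v$, the matrix
\[
D=Y^\circ-\theta\bar U\bar V^\T=\theta(\tilde U\bar V^\T+\bar U\tilde V^\T+\tilde U\tilde V^\T)+W
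\]
is a sum of four uncorrelated terms. Its covariance operator is $K^{-1}\theta^2e_ue_v(\mathcal L+o(1))$, where
\[
\mathcal L\Lambda=e_u^{-1}\bar U\bar U^\T\Lambda+e_v^{-1}\Lambda\bar V\bar V^\T+\Big(1+\frac{\Delta}{e_ue_v}\Big)\Lambda .
\]
Also $\E[\tilde U\,(D,\Lambda)\mid R_u,R_v]=K^{-1}\theta e_u\Lambda\bar V$.

The spectra of $e_u^{-1}\bar U\bar U^\T$ and $e_v^{-1}\bar V\bar V^\T$ converge to the laws of $\rho_u\mathsf x$ and $\rho_v\mathsf y$. Diagonalizing both matrices shows that the linear least-squares estimator $\bar U+(\theta e_v)^{-1}(\mathcal L^{-1}D)\bar V$ has limiting error $e_u(1-\kappa_u)$. Since $\mathcal L\ge1$ is bounded, $\mathcal L^{-1}$ is approximated by polynomials in $\mathcal L$. These give matrix polynomials whose errors approach this value.\qed

\section{Proofs of Theorems~\ref{thm:se}--\ref{thm:iter}}\label{app:main}
\subsection{Proof of Theorem~\ref{thm:se}}
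We show by induction that $F_t\lto\sF_t\in\cP_u$ and $U_t\lto\mu_{u,t}\sU_*+\sZ_{u,t}$, where the $\sZ_{u,t}$ lie in $\cS_u$ and have the covariance \eqref{eq:par}. The same is shown for $v$.

Assume this up to time $t-1$. Lemma~\ref{lem:tr}(a) gives $F_t\lto\sF_t$. This variable depends only on $\omega$ and on $\sZ_{u,s}$, $s<t$. So its projection on the Gaussian space $\cS_u$ lies in the span of these $\sZ_{u,s}$. The projection vanishes by \eqref{eq:div}. Thus $\sF_t\in\cP_u$, and $[F_t]_L\lto\sF_t$ by Lemma~\ref{lem:tr}(c).

The Gaussian matrices $U^\circ,F_s^\circ$ can be built from $\Xi$. They also have limits in $\cP_u$, with the same Gram matrix as $(\sU_*,\sF_{\le t})$. Lemmas~\ref{lem:tr}(b) and~\ref{lem:fock}(b) now give the last claim of the theorem, and show that $U_t$ has a limit $\xi$.

By Lemma~\ref{lem:fock}(a), the projection of $\xi$ on $\cP_u$ lies in the span of $\sU_*,\sF_1,\dots,\sF_t$. By \eqref{eq:par} and \eqref{eq:tr}, $\xi-\mu_{u,t}\sU_*$ is orthogonal to this span. Hence it lies in $\cS_u$, which closes the induction. By \eqref{eq:class}, elements of $\cS_u$ are jointly Gaussian and independent of $(\sU_*,\sA)$. Lemma~\ref{lem:tr}(a) finishes the proof.\qed

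\subsection{Proof of Theorem~\ref{thm:iter}}
For $x\in H_u$ and a subspace $E\subset H_u$, put
\[
J(x)=2\ip x{\sU_*}-\|x-\ip x{\sU_*}\sU_*\|^2,\qquad\snr(E)=\sup_{x\in E}J(x).
\]
Optimizing over the scale of $x$ gives $\dist(\sU_*,E)^{-2}=1+\snr(E)$. If $k\in\cP_u$ and $r\in\R\sU_*+\cS_u$, their components orthogonal to $\sU_*$ are orthogonal to each other. Hence $J(k+r)=J(k)+J(r)$. For subspaces $\cK\subset\cP_u$ and $\cR\subset\R\sU_*+\cS_u$ this gives
\begin{equation}\label{eq:add}
\dist(\sU_*,\cK+\cR)^{-2}=1+\snr(\cK)+\snr(\cR).
\end{equation}

\emph{Spaces of available information.} Put $x_u=\sU_*$, $x_v=\sV_*$ and $x_y=\Gamma$. Start from $\cR_s^0=\{0\}$ for $s\in\{u,v,y\}$, and define the following closed subspaces for $t\ge1$.
\begin{itemize}
\item $\cC_s^t$ consists of the centered $L^2$ functions of the side information, $\Xi$, and the variables in $\cR_s^{t-1}$.
\item $\cK^t_s=\cC^t_s\cap\cP_s$ for $s=u,v$, and $\cK_y^t=\cC_y^t\cap\cP_y\cap\Gamma^\perp$.
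\item $\cM^t$ is the closure of the algebra generated by $\mathsf Y,\cK_u^t,\cK_v^t,\cK_y^t$.
\item $\cR^t_s=\cM^t_s\cap(\R x_s+\cS_s)$.
\end{itemize}
All four families increase with $t$, by induction. We claim that
\begin{equation}\label{eq:split}
\cC_s^t=\overline{\cK_s^t+\cR_s^{t-1}},\qquad\cM_s^t=\cK_s^t+\cR_s^t .
\end{equation}

For the first identity, let $f\in\cC_s^t$ depend on finitely many $r_i=c_ix_s+\sZ_i\in\cR_s^{t-1}$, with $\sZ_i\in\cS_s$. Such $f$ are dense. If $s=u$ or $v$, the projection of $f$ on $\cS_s$ has the form $\sum b_i\sZ_i$, and then $f-\sum b_ir_i\in\cK_s^t$. If $s=y$, the $r_i$ belong to the Gaussian space $\R\Gamma+\cS_y$, which is independent of $\Xi$. The projection of $f$ on that space has the form $\sum b_ir_i$, and again $f-\sum b_ir_i\in\cK^t_y$.

For the second identity, Lemma~\ref{lem:fock}(a) shows that the projection on $\cP_s$ of any $\xi\in\cM_s^t$ has the form $cx_s+k$ with $k\in\cK_s^t$. Then $\xi-k\in\cR_s^t$.

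It follows from \eqref{eq:split} that
\begin{equation}\label{eq:nest}
\cC_s^t\subset\cM_s^t\subset\cC_s^{t+1}.
\end{equation}
Every matrix of an iterative algorithm therefore has a limit in some $\cM^t$. Operations (a) and (b) of Definition~\ref{def:alg} preserve $\cM^t$ by Lemma~\ref{lem:tr}(b). Operation (c) maps $\cM_s^t$ into $\cC_s^{t+1}$ by Lemma~\ref{lem:tr}(a).

\emph{Identification of the recursion.} We show by induction that $\snr(\cK_u^t)=\rho_{u,t}$ and $\snr(\cR_u^t)=\gamma_{u,t}$, both finite, and likewise for $v$.

Let $r$ be the projection of $\sU_*$ on $\cR_u^{t-1}$. The orthogonal complement of $r$ in $\cR_u^{t-1}$ is orthogonal to $\sU_*$, so it lies in $\cS_u$. It is therefore independent of $(\omega,r)$. So $r$, together with $\sA$, is sufficient for $\sU_*$. It is a scalar Gaussian observation at signal-to-noise ratio $\gamma_{u,t-1}$, or zero if that ratio is zero. Hence
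\begin{equation}\label{eq:d1}
\dist(\sU_*,\cC_u^t)^2=\mmse_u(\gamma_{u,t-1})>0 .
\end{equation}
By \eqref{eq:add} and \eqref{eq:split}, $\snr(\cK_u^t)=\rho_{u,t}<\infty$.

Next let $k_u,k_v$ be the projections of $\sU_*,\sV_*$ on $\cK_u^t,\cK_v^t$. Apply Lemma~\ref{lem:fock}(c) with
\[
E=\mathrm{span}(\sU_*,\sV_*,\Gamma,k_u,k_v),\qquad E'=(\cK_u^t\ominus k_u)\oplus(\cK_v^t\ominus k_v)\oplus\cK_y^t,
\]
and with $\mathfrak B$ generated by $\mathsf Y,k_u,k_v$. The three targets lie in $\cF(E)$, so their distances to $\cM^t$ equal their distances to $\mathfrak B$.

If $\rho_{u,t}>0$, a multiple of $k_u$ has the same Gram matrix with $\sU_*$ as $R_u$ has with $U^\circ$. If $\rho_{u,t}=0$, then $k_u=0$, and Lemma~\ref{lem:fock}(c) shows that $R_u$ can be dropped from Definition~\ref{def:ch}. Lemma~\ref{lem:fock}(b) therefore gives
\begin{equation}\label{eq:d2}
\dist(\sU_*,\cM_u^t)^2=m_u(\rho_t),\qquad\dist(\sU_*\cdot\sV_*^\T,\cM_y^t)^2=m_s(\rho_t).
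\end{equation}
We have $m_u(\rho_t)>0$ by Lemma~\ref{lem:ch}(a). So \eqref{eq:add} and \eqref{eq:split} give $\snr(\cR_u^t)=\gamma_{u,t}<\infty$.

The spaces increase, so the sequences in \eqref{eq:rec} are nondecreasing and $m_s(\rho_t)$ is nonincreasing. By \eqref{eq:nest}, \eqref{eq:d1} and \eqref{eq:d2}, every element of every $\cM^t$ has squared distance at least $\MSE_u^*$, $\MSE^*_v$ or $\MSE^*_s$ from the corresponding target.\qed

\subsection{Proof of Theorem~\ref{thm:ach}}
Finiteness and monotonicity were just shown. Call $x\in H_u$ \emph{$\rho$-calibrated} if $\ip x{\sU_*}=\sqrt\rho$ and $\|x\|^2=1+\rho$. We show by induction that $\sF_t$ and $\sU_t$ can be made arbitrarily close to $\rho_{u,t}$- and $\gamma_{u,t}$-calibrated, in the sense of these two numbers.

The projection of $\sU_*$ on a closed subspace, divided by the squared distance, maximizes $J$ on that subspace. If the subspace splits as in \eqref{eq:add}, this maximizer is the sum of the maximizers on the two parts. The maximizer on a part with $\snr=\rho>0$ is $\sqrt\rho$ times a $\rho$-calibrated element.

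Apply this first to the centered functions of $(\sU_{t-1},\sA)$, and then to the closed algebra generated by $\mathsf Y,\sF_t,\mathsf G_t$. Both spaces split as in \eqref{eq:split}. We find that, with calibrated inputs and exact projections, \eqref{eq:opt} produces a calibrated $\sF_t\in\cP_u$ and a calibrated $\sU_t\in\R\sU_*+\cS_u$.

Now approximate the first projection in $L^2$ by a bounded Lipschitz function, and the second by a matrix polynomial. For fixed approximations, all second moments depend continuously on the calibration of the inputs. For the matrix step this is Lemma~\ref{lem:fock}(b). The coefficients enforcing \eqref{eq:div} and \eqref{eq:tr} are also continuous, because a calibrated input has a nonzero component orthogonal to $\sU_*$. The outputs then lie in $\cP_u$ and $\R\sU_*+\cS_u$, so these conditions hold for all earlier times as well.

Choose the accuracies backwards from the last step. Estimate $U_*$ by a bounded Lipschitz approximation of $\phi_t$ applied to $U_t$. Estimate $U_*V_*^\T$ by a near-minimizer for $m_s(\rho_t)$ applied to $(Y,[F_t]_L,[G_t]_L)$. Theorem~\ref{thm:se} gives the stated errors.\qed

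\section{Proof of Theorem~\ref{thm:ld}}
Here $W=\Gamma$, so $Y$ is tame. On edges of shape $y$ we use normalized Hermite polynomials in $\Gamma$ as labels. On edges of shape $u$ we use an orthonormal basis of the centered polynomials in $\sU_*$ with coefficients depending on $\sA$. We choose it to begin with a basis of the centered functions of $\sA$. The remaining basis elements are called \emph{hidden}, and they satisfy $\E[h\mid\sA]=0$. Do the same for shape $v$.

A diagram is \emph{visible} if it has no hidden label. An \emph{observable} is a polynomial array that is an estimator of bounded degree.

Averaging an estimator over permutations does not increase its risk, so we may assume that it is an observable $f=\sum_\alpha c_\alpha(K)Z_\alpha$. The sum runs over a fixed finite list of diagrams, not necessarily SP or connected. Pass to a subsequence that attains the lower limit of the risk, which we may assume finite. The coefficients are then bounded, and we may assume $c_\alpha(K)\to c_\alpha$.

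Let $\xi=\sum_{\alpha\ \mathrm{SP}}c_\alpha\alpha$. Each target is an SP diagram, so by orthogonality the limiting risk is at least the squared distance from the target to $\xi$. By Appendix~\ref{app:main}, it suffices to prove that $\xi\in\cM^t$ for some $t$.

\emph{Step 1: removing the visible diagrams.} The \emph{weight} of a diagram is the pair (total Hermite degree, number of vertices), ordered lexicographically. We give $1_a$ the weight $(0,1)$. For every visible SP diagram $\alpha$ we construct a tame observable $p_\alpha$. Its limit will lie in some $\cM^t$ and equal $\alpha$ plus diagrams of smaller weight.

For an edge of shape $u$ or $v$, take $p_\alpha=Z_\alpha$. For an edge of shape $y$ with label $h$, take the array $h(Y[i,j])-\E h(Y[i,j])$. Expanding $h$ around $\Gamma$ shows that all terms other than $h(\Gamma)$ have smaller Hermite degree. For a series composition take the matrix product of the arrays already built. For a parallel composition take their entrywise product minus its expectation.

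These arrays are tame by Lemma~\ref{lem:prod}. Their limits lie in some $\cM^t$ by Lemma~\ref{lem:tr}(b) and \eqref{eq:nest}. In the gluing expansion, doubled edges never increase the Hermite degree, and identifications reduce the number of vertices. So the composition $\alpha$ is the only term of full weight.

Take a heaviest visible SP diagram $\alpha$ with $c_\alpha\neq0$, subtract $c_\alpha p_\alpha$ from $f$, and repeat. Each step replaces one diagram by finitely many lighter ones, so the process stops. It changes $\xi$ by an element of some $\cM^t$. It remains to prove the following.

\emph{Step 2: if an observable has $c_\alpha=0$ for all visible SP diagrams, then $c_\alpha=0$ for all SP diagrams.} Suppose not. Among the SP diagrams with $c_\alpha\ne0$, choose $\alpha$ of largest total Hermite degree $g$. It has a hidden label, which by symmetry we take on an edge of shape $u$. Fix an injective placement of $\alpha$, identify its vertices with their images, and let $\{i,k\}$, $i\in I_1$, $k\in I_3$, be this edge. From now on $f$ denotes the rescaled entry at the roots.

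Let $\omega'$ be obtained from $\omega$ by resampling $U_*[i,k]$ conditionally on $A_{ik}$, and let $\tau$ be the resulting change in $U_*[i,k]$. Subtracting $\theta K^{-1/2}\tau V_*[j,k]$ from $\Gamma[i,j]$ for every $j\in I_2$ restores $Y$. Since $f$ is observable, Taylor's formula gives the finite expansion
\begin{equation}\label{eq:taylor}
f(\omega)=\sum_{r\ge0}\frac{(-\theta\tau)^r}{r!\,K^{r/2}}\sum_{j_1,\dots,j_r\in I_2}\ \prod_{l=1}^rV_*[j_l,k]\cdot\frac{\partial^rf(\omega')}{\partial\Gamma[i,j_1]\cdots\partial\Gamma[i,j_r]} .
\end{equation}
Multiply by the product of the labels of the placed copy of $\alpha$, evaluated at $\omega'$, and take expectations. The left side vanishes, because the hidden label has conditional mean zero given $\omega$. The term $r=0$ equals $K^{-n_\alpha/2}c_\alpha(K)|\mathrm{Aut}(\alpha)|$. We show that all other terms are $o(K^{-n_\alpha/2})$, which contradicts $c_\alpha\ne0$.

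Fix $r\ge1$, put $\mathcal J=\{j_1,\dots,j_r\}$, and consider a placed diagram $\beta$ in $f$ with a nonzero contribution. By orthonormality, $\beta$ agrees with $\alpha$ except on the edges $\{i,k\}$, $\{i,j\}$ and $\{j,k\}$ with $j\in\mathcal J$. Its Hermite degree on $\{i,j\}$ exceeds that of $\alpha$ by the multiplicity of $j$. In particular its total Hermite degree is $g+r$.

The vertices of $\beta$ are those of $\alpha$ together with $\mathcal J$, except that $k$ may be absent. Let $\iota$ be the number of elements of $\mathcal J$ outside $\alpha$. Let $\nu=1$ if $k$ is absent, and $\nu=0$ otherwise. Then $n_\beta=n_\alpha+\iota-\nu$, and there are $O(K^\iota)$ choices of indices. The total contribution of such terms is therefore
\[
O\big(|c_\beta(K)|\,K^{-n_\alpha/2}\,K^{(\iota+\nu-r)/2}\big).
\]
We show that $\iota+\nu-r\le0$, and that equality forces $\beta$ to be SP. In that case $c_\beta=0$ by the maximality of $g$.

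Suppose $\nu=0$. Then $\iota\le r$, and equality means that the $j_l$ are distinct and lie outside $\alpha$. Each factor $V_*[j_l,k]$ is centered, so $\beta$ must contain the edge $\{j_l,k\}$. Thus $\beta$ arises from $\alpha$ by replacing the edge $\{i,k\}$ with the parallel composition of $r$ paths $i$--$j_l$--$k$ and possibly an edge. This is SP.

Suppose $\nu=1$. Then $k$ is not a root, so it has degree at least two in $\alpha$. Each of its edges other than $\{i,k\}$ must be matched by a factor $V_*[j,k]$. So $\mathcal J$ meets $\alpha$, and $r\ge\iota+1$. In case of equality all the $j_l$ are distinct. One lying outside $\alpha$ would leave a centered factor $V_*[j_l,k]$ unmatched. Hence $\iota=0$, $r=1$, and $k$ has exactly two neighbors, $i$ and $j_1$.

A non-root vertex of degree two in an SP diagram is the junction of two consecutive single-edge blocks. The diagram $\beta$ arises by replacing these two blocks with an edge $\{i,j_1\}$, merged with that edge if it is already present. Since $i$ and $j_1$ have different colors, $\beta$ is SP. This proves Step 2 and the lower bound.

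For sub-Gaussian priors, polynomials are dense in $L^2$ of the scalar channel output. In the proof of Theorem~\ref{thm:ach}, use polynomial denoisers, center them by their expectations, and omit the clipping. All iterates are then tame observables by Lemma~\ref{lem:prod}, and the same argument gives errors approaching the lower bound.\qed

\section{Proofs of Propositions~\ref{prop:bayes} and~\ref{prop:rev}}
\subsection{Proof of Proposition~\ref{prop:bayes}}
Theorem~\ref{thm:ach}, whose final denoiser is bounded, shows that the upper limit of the Bayes risk is at most $\MSE_u^*$. By Theorem~\ref{thm:iter}, it suffices to approximate the posterior mean by an iterative algorithm.

Write $X=(U,V)$ and $|X|^2=(\|U\|_F^2+\|V\|_F^2)/K$. The posterior density is proportional to $e^{-K\mathcal E(X)}$, where
\[
\mathcal E(X)=\frac1K\sum\psi(U[i,k];A_{ik})+\frac1K\sum\psi(V[j,k];B_{jk})+\frac12\|Y-\theta UV^\T\|_F^2
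\]
and each factor has its own $\psi$. Choose $L$ so that $(U_*,V_*)$ lies in the convex set $\mathcal D=\{\|U\|_\op,\|V\|_\op\le L\}$ with probability tending to one. On $\mathcal D$, and for $\theta\le1$, the Hessian of the last term has norm $O(\theta)$ with probability tending to one. So for $\theta\le\theta_0$ the Hessian of $\mathcal E$ on $\mathcal D$ lies between $c/2$ and a constant $C'$.

Let $dX_s=-\nabla\mathcal E(X_s)\,ds+\sqrt2\,d\mathcal B_s$, where the entries of $\mathcal B$ are independent Brownian motions of variance $s/K$, and start it from a posterior sample. Since $(X,\nabla\mathcal E(X))\ge-C_1(1+\|X\|_F^2)$ for a finite data-dependent $C_1$, the diffusion does not explode. It is stationary. So at each fixed time $(X_s,Y,A,B)$ has the law of $(U_*,V_*,Y,A,B)$. In particular $X_s\in\mathcal D$ with probability tending to one, its entries average to $o(1)$, and $|\nabla\mathcal E(X_s)|$ has a bounded second moment.

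For a step size $h\le1/C'$, define $X^0=0$ and
\[
X^{n+1}=\Big[\mathrm{center}\big(X^n-h\nabla\mathcal E(X^n)+\sqrt2\,(\mathcal B_{(n+1)h}-\mathcal B_{nh})\big)\Big]_L,
\]
where centering and clipping act on each factor. With probability tending to one this coincides with an iterative algorithm.

Centering and clipping are Euclidean projections onto convex sets, and they move $X_{(n+1)h}$ by $o(1)$. The gradient step contracts distances in $\mathcal D$ by the factor $1-ch/2$. For $0\le s-nh\le h$, stationarity and the Lipschitz bound on $\mathcal D$ give
\[
\E|\nabla\mathcal E(X_s)-\nabla\mathcal E(X_{nh})|\le C\sqrt h+o(1).
\]
Therefore $d_n=\E|X^n-X_{nh}|$ satisfies $d_{n+1}\le(1-ch/2)d_n+Ch^{3/2}+o(1)$, and so
\[
d_n\le Ce^{-cnh/2}+C\sqrt h+o(1).
\]
Higher moments of $|X^n-X_{nh}|$ are bounded, so the distance is also small in $L^2$.

Run $l$ copies with independent Brownian motions, and couple them to diffusions started from conditionally independent posterior samples. The average of the $l$ diffusions is within $O(l^{-1/2})$ of the posterior mean in $L^2$. So the average of the $l$ outputs approximates the posterior mean to any desired accuracy. This average is bounded, so Theorem~\ref{thm:iter} also applies to its expected error.\qed

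\subsection{Proof of Proposition~\ref{prop:rev}}
Let $\mmse^0$ be the scalar error of either prior without side information. The first map in \eqref{eq:rec} is
\[
T_\epsilon(\gamma)=\frac1{(1-\epsilon)\mmse^0(\gamma)}-1-\gamma .
\]

\emph{(a)} For a variable of unit variance with all moments finite, $\mmse^0(\gamma)=1-\gamma+O(\gamma^2)$ as $\gamma\to0$ \cite{GWSV}. So $T_\epsilon(\gamma)\le C_1(\gamma^2+\epsilon)$ for $\gamma\le1$ and $\epsilon\le1/2$. By Lemma~\ref{lem:ch}(a), $\bar\gamma_t=\max(\gamma_{u,t},\gamma_{v,t})$ satisfies
\[
\bar\gamma_t\le2C_0C_1(\bar\gamma_{t-1}^2+\epsilon)\qquad\text{whenever }\bar\gamma_{t-1}\le1 .
\]
For small $\epsilon$, induction gives $\bar\gamma_t\le4C_0C_1\epsilon$ for all $t$. Hence $\MSE_u^*,\MSE_v^*\ge1-C\epsilon$. Larger $\epsilon$ are covered by increasing $C$.

\emph{(b)} Here $\Delta=0$. The variables $\mathsf x,\mathsf y$ are bounded with mean one, so Lemma~\ref{lem:ch}(b) gives
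\[
\gamma_{u,t}\ge(1+\rho_{u,t})\kappa_u\ge c\,\frac{(1+\rho_{u,t})\rho_{v,t}}{1+\rho_{u,t}+\rho_{v,t}}\ge\frac c2\min(\rho_{u,t},\rho_{v,t}),
\]
and likewise for $\gamma_{v,t}$. Rounding to the nearest point of the support shows that $\mmse^0$ decays exponentially. So there is $\gamma_0>0$ with $T_\epsilon(\gamma)\ge4\gamma/c$ for all $\gamma\ge\gamma_0$ and all $\epsilon$.

Since $\rho_{u,1}=\rho_{v,1}=\epsilon/(1-\epsilon)$, we have $\min(\gamma_{u,1},\gamma_{v,1})\ge\gamma_0$ for $\epsilon$ close to one. This minimum then at least doubles at every step, so both errors tend to zero.\qed

\begin{thebibliography}{99}\small
\bibitem{KMZ} F. Krzakala, M. M\'ezard, and L. Zdeborov\'a, ``Phase diagram and approximate message passing for blind calibration and dictionary learning,'' in \emph{Proc. IEEE ISIT}, 2013.
\bibitem{KKMSZ} Y. Kabashima, F. Krzakala, M. M\'ezard, A. Sakata, and L. Zdeborov\'a, ``Phase transitions and sample complexity in Bayes-optimal matrix factorization,'' \emph{IEEE Trans. Inf. Theory}, 2016.
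\bibitem{MV} A. Montanari and R. Venkataramanan, ``Estimation of low-rank matrices via approximate message passing,'' \emph{Ann. Statist.}, 2021.
\bibitem{MWu} A. Montanari and Y. Wu, ``Statistically optimal first-order algorithms: a proof via orthogonalization,'' \emph{Inf. Inference}, 2024.
\bibitem{MWein} A. Montanari and A. S. Wein, ``Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation,'' \emph{Probab. Theory Related Fields}, 2025.
\bibitem{FJSW} D. Fu, C. Jones, Y. Sohn, and A. S. Wein, ``Degree-$o(n)$ optimality of approximate message passing,'' arXiv:2611.35830.
\bibitem{DLM} R. Dudeja, S. Liu, and J. Ma, ``Optimality of approximate message passing for spiked matrix models with rotationally invariant noise,'' arXiv:2405.18081.
\bibitem{MP} J. Ma and L. Ping, ``Orthogonal AMP,'' \emph{IEEE Access}, 2017.
\bibitem{RSF} S. Rangan, P. Schniter, and A. K. Fletcher, ``Vector approximate message passing,'' \emph{IEEE Trans. Inf. Theory}, 2019.
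\bibitem{CLM} H. Chen, S. Liu, and J. Ma, ``Orthogonal approximate message passing algorithms for rectangular spiked matrix models with rotationally invariant noise,'' arXiv:2602.03283; extended version, arXiv:2512.19334.
\bibitem{CSB} Q. Chen, R. Skerk, J. Barbier, F. Camilli, J. Ma, and H. Zhang, ``Information-theoretic limits for rectangular spiked matrix models with rotationally invariant noise,'' arXiv:2610.16797.
\bibitem{PSC} J. T. Parker, P. Schniter, and V. Cevher, ``Bilinear generalized approximate message passing,'' arXiv:1310.2632.
\bibitem{MKMZ} A. Maillard, F. Krzakala, M. M\'ezard, and L. Zdeborov\'a, ``Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising,'' \emph{J. Stat. Mech.}, 2022.
\bibitem{AHBM} M. Akrout, A. Housseini, F. Bellili, and A. Mezghani, ``Bilinear generalized vector approximate message passing,'' arXiv:2009.06854.
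\bibitem{BABP} J. Bun, R. Allez, J.-P. Bouchaud, and M. Potters, ``Rotational invariant estimator for general noisy matrices,'' \emph{IEEE Trans. Inf. Theory}, 2016.
\bibitem{PM} F. Pourkamali and N. Macris, ``Rectangular rotational invariant estimator for general additive noise matrices,'' in \emph{Proc. IEEE ISIT}, 2023.
\bibitem{HCMZY} Z. He, Q. Chen, J. Ma, H. Zhang, and X. Yuan, ``Extensive-rank matrix denoising under i.i.d. non-Gaussian noise,'' arXiv:2611.29179.
\bibitem{Sem} G. Semerjian, ``Matrix denoising: Bayes-optimal estimators via low-degree polynomials,'' arXiv:2402.16719.
\bibitem{BCKO} J. Barbier, F. Camilli, J. Ko, and K. Okajima, ``Phase diagram of extensive-rank symmetric matrix factorization beyond rotational invariance,'' \emph{Phys. Rev. X}, 2025.
\bibitem{AMP} K. Ahn, D. Medarametla, and A. Potechin, ``Graph matrices: norm bounds and applications,'' arXiv:1604.03423.
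\bibitem{JP} C. Jones and L. Pesenti, ``Fourier analysis of iterative algorithms,'' arXiv:2404.07881.
\bibitem{SW} R. Speicher and A. Wendel, ``Entrywise application of non-linear functions on orthogonally invariant matrices,'' arXiv:2412.06943.
\bibitem{MS} J. A. Mingo and R. Speicher, \emph{Free Probability and Random Matrices}, Springer, 2017.
\bibitem{JPRTX} C. Jones, A. Potechin, G. Rajendran, M. Tulsiani, and J. Xu, ``Sum-of-squares lower bounds for sparse independent set,'' in \emph{Proc. IEEE FOCS}, 2021.
\bibitem{BS} Z. Bai and J. W. Silverstein, \emph{Spectral Analysis of Large Dimensional Random Matrices}, Springer, 2010.
\bibitem{GWSV} D. Guo, Y. Wu, S. Shamai, and S. Verd\'u, ``Estimation in Gaussian noise: properties of the minimum mean-square error,'' \emph{IEEE Trans. Inf. Theory}, 2011.
\end{thebibliography}

\end{document}
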